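\documentclass[a4paper,11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{parg}[thm]{}

\newcommand{\pr}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\N}{\mathcal{N}_1}
\newcommand{\Nu}{\mathcal{N}^1}
\newcommand{\K}{\mathcal{K}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\w}{\widetilde}
\newcommand{\wi}{\widehat}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\ord}{\operatorname{ord}}

\title{On Fano manifolds with many independent divisors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}
Consider a complex Fano manifold $X$ of dimension $n$, and the spaces $\N(X)$ and $\Nu(X)$ of numerical classes of curves and of divisors, both of dimension $\rho_X$. The curves lying in a closed subset $Z\subseteq X$ span a subspace $\N(Z,X)\subseteq\N(X)$, and we set
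$$c(Z):=\codim\N(Z,X)\geq\rho_X-\rho_Z.$$
For divisors, Casagrande found a bound on this number which does not involve $n$.
\begin{thm}[\cite{Cas12}, Th.~1.1]\label{cas}
If $X$ is a Fano manifold and $D\subset X$ is a prime divisor, then $c(D)\leq 8$.
\end{thm}
The maximum of $c(D)$ is the Lefschetz defect of $X$, see the survey \cite{Cas23}. Fano manifolds with defect $2$ are studied in \cite{Cas14,Cas26}, and those with defect $3$ in \cite{CRS}.

By Th.~\ref{cas}, a Fano manifold has at most nine pairwise disjoint divisors with linearly independent classes. The theorem also implies that a surface or a $3$-fold which is the image of a Fano manifold has Picard number at most $9$ or $10$, respectively \cite[\S 1]{Cas12}. Its proof rests on the classification of extremal contractions with one-dimensional fibers. In higher codimension one meets small contractions, and no such classification is available.

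Our main result gives bounds, again independent of $n$, in every codimension. We make no assumption on the contractions of $X$.
\begin{thm}\label{main}
For every integer $s\geq 1$ there is an integer $b(s)$ such that the following hold for every Fano manifold $X$, of any dimension.
\begin{enumerate}[$(i)$]
\item Let $D_1,\dotsc,D_r$ be effective divisors in $X$ with linearly independent classes. If $r>b(s)$, then some $s+1$ of them have a common point.
\item Let $Z\subset X$ be a closed subset which is joined to the general point of $X$ by a chain of rational curves of total anticanonical degree at most $s$. Then $c(Z)\leq b(s)$.
\end{enumerate}
\end{thm}
For $s=1$, statement $(i)$ is the bound on disjoint divisors recalled above, except for the value of the constant. Applied to pull-backs of general very ample divisors, $(i)$ gives $\rho_Y\leq b(\dim Y)$ for every morphism from $X$ onto a projective variety $Y$. Taking $Y=X$, one recovers the boundedness of $\rho_X$ in each dimension \cite{KMM}.

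Both parts of Th.~\ref{main} follow from one statement. Given a subspace $\K\subseteq\Nu(X)$, the \emph{rank} $\rk F$ of a subvariety $F\subseteq X$ is the rank of the restriction $\K\to\Nu(F)$. We say that $\K$ is \emph{$s$-thin} if every subvariety $F\subseteq X$ contains a subvariety $F'$ with
$$\dim F'\geq\dim F-s\qquad\text{and}\qquad\rk F'\leq s.$$
\begin{thm}\label{thin}
For every $s\geq 1$ there is an integer $b(s)$ such that, for every Fano manifold $X$, every $s$-thin subspace of $\Nu(X)$ has dimension at most $b(s)$.
\end{thm}
Let us say what we do not prove. Our $b(s)$ is not explicit, and says nothing on the expected inequality $\rho_X\leq\frac92 n$ (when the pseudoindex is at least $2$, a linear bound is given by the generalized Mukai conjecture, proved in \cite{OAI}). Nor do we bound $c(Z)$ in terms of $\codim Z$ alone; Prop.~\ref{anyZ} is what the method gives for an arbitrary $Z$.

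\medskip

The paper is organized as follows. Section \ref{prel} recalls what we need on rational curves with two marked points, mainly a relation among divisors due to Lee and Pandharipande \cite{LP}. In section \ref{cov} we show that many independent covering families of rational curves, of controlled degrees, generate subvarieties of large dimension (Prop.~\ref{orbits}).

The proof of Th.~\ref{thin} takes sections \ref{chains}, \ref{constr} and \ref{proof}. If $\K$ is thin and very large, after shrinking it we find a subvariety $Z$ of rank zero such that all subvarieties of larger dimension have large rank. In section \ref{chains} we deduce that chains of rational curves which start on $Z$, and have independent classes, behave as deformation theory predicts. The model here is the dimension estimate for chains of unsplit families, as in \cite{ACO}.

Section \ref{constr} is the core of the paper. As in the special MMPs of \cite{Cas12,Cas14}, we move $-K_X$ along a line until it reaches a wall. However we never modify $X$: the walls are read on boundary divisors of spaces of very free curves. By iterating we get a class $A\in -K_X+\K$ and a long chain of $A$-trivial curves with independent classes. On the other hand, the $A$-trivial curves connected to this chain cover a set of bounded dimension. In section \ref{proof} we smooth the chain and contradict Prop.~\ref{orbits}. Section \ref{last} contains complements and examples.

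\stepcounter{thm}
\subsection*{Notations}
Numerical classes and divisors have rational coefficients. Subvarieties are closed and irreducible. We set $H:=-K_X$ and $\deg\beta:=H\cdot\beta$ for $\beta\in\N(X)$. An \emph{irreducible rational curve} is a non-constant morphism $\pr^1\to X$, and a \emph{line} is one of degree $1$. A curve $C$ is \emph{$A$-trivial} if $A\cdot C=0$. We refer to \cite[II.3, IV.3]{Kol96} for free and very free curves; recall that any two points of $X$ lie on a very free curve. The negativity lemma is \cite[Lemma 3.39]{KM}.

\section{Preliminaries on rational curves with two marked points}\label{prel}
\begin{parg}[Stable maps]\label{stable}
For $\beta\neq 0$ let $M(\beta)$ be the moduli space of stable maps to $X$ of genus zero and class $\beta$, with two marked points \cite{FP}. The evaluation maps are denoted by $p$ and $q$; we say that a curve starts at $p$ and ends at $q$. Every component of $M(\beta)$ has dimension at least $n+\deg\beta-1$.

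The \emph{spine} of such a curve is the chain of components joining the marked points. The connected trees attached to the spine are its \emph{branches}. The nodes of the spine are called \emph{joints}, and they cut the curve into \emph{pieces}. Each piece is again a stable map with two marked points, and has positive degree. A piece of degree one is either a line, or a \emph{ghost}, namely a contracted component with a line as its only branch.

The \emph{partial class} of a joint is the sum of the classes of the pieces preceding it. The curves having $\alpha$ as a partial class form the image of the finite gluing morphism $M(\alpha)\times_XM(\beta-\alpha)\to M(\beta)$. They are the zeros of a section of a line bundle $\Delta_\alpha$ on the moduli stack, given locally by the smoothing parameter of the joint.

A \emph{family} will be a family of such stable maps over a smooth, irreducible, projective variety $S$. Every subvariety of $M(\beta)$ is the image of a family. We make generically finite base changes without mention, so that the pieces and the branches of the general member form families too. For $L\in\Nu(X)$ set
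$$\Theta(L):=\sum_\alpha(L\cdot\alpha)\Delta_\alpha,$$
and let $\psi$ be the cotangent class at the second marked point. Then on $S$:
\begin{equation}\label{LP}
p^*L+\Theta(L)\equiv q^*L+(L\cdot\beta)\psi.
\end{equation}
For $L$ very ample this is the pull-back of \cite[Th.~1]{LP}, and the general case follows by linearity.

If $L$ vanishes on the partial classes of the general member, then $\Theta(L)$ is an actual divisor on $S$. In this situation, $\Theta(L)$ is additive when we glue two families of which the first is $L$-trivial. It changes sign when we exchange the marked points of an $L$-trivial family, and it is zero for a family of degree one.
\end{parg}

Fix a subspace $\K\subseteq\Nu(X)$. We call \emph{rank} of a family $S$ the dimension $\rk S$ of the span, in the dual space $\K^*$, of the pieces of its general member. Clearly $\rk S\leq\deg\beta$.
\begin{lemma}\label{descent}
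Let $S$ be a family with $\rk p(S)=0$ and $\rk q(S)>\rk S$. Then there is a subfamily $S'$ with $\dim q(S')=\dim q(S)-1$ and $\rk S'>\rk S$.
\end{lemma}
\begin{proof}
Cutting $S$ by general very ample divisors, we can assume that $q$ is generically finite. Some $D\in\K$ vanishes on the pieces of the general member, but not on $q(S)$. By \eqref{LP} we have $\Theta(D)\equiv q^*D\not\equiv 0$. By the negativity lemma, $\Theta(D)$ has a component which is not contracted by $q$. The curves in this component have a partial class $\alpha$ with $D\cdot\alpha\neq 0$, so we can take it as $S'$.
\end{proof}

\begin{parg}[Forgetting the branches]\label{Q}
Ghosts may move in large families, so we count dimensions in a contraction of $M(\beta)$. Embed $X$ in $\pr^N$, and let $Q(\beta)$ be the image of $M(\beta)$ in the moduli space of stable quotients \cite[\S 5]{MOP}. The morphism $M(\beta)\to Q(\beta)$ remembers only the spine, its map to $X$, and the position and the degree in $\pr^N$ of each branch. We use finitely many classes at a time, so we can choose the embedding in such a way that these degrees determine the classes.

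Joints, pieces, $p$ and $q$ make sense on $Q(\beta)$. Gluing identifies $Q(\alpha)\times_XQ(\beta-\alpha)$ with the locus where $\alpha$ is a partial class; the first projection is the \emph{truncation} at $\alpha$. We will use the following two facts.
\begin{enumerate}[$(a)$]
\item This locus is locally the zero set of one function. Thus, given subvarieties $T_0\subseteq T\subseteq Q(\beta)$ with $T_0$ inside the locus, there is a subvariety $T'$ of the locus with $T_0\subseteq T'\subseteq T$ and $\dim T'\geq\dim T-1$. We say that $T'$ is obtained by \emph{imposing a joint}.
\item Let $T$ be a subvariety of $Q(\alpha)$, or of $X$ if $\alpha=0$. Every component of $T\times_XM(\beta)$ has dimension at least $\dim T+\deg\beta-1$. The map to $Q(\alpha+\beta)$ is injective on the open subset where the second curve is irreducible. This open subset is dense if $\deg\beta=1$, because the second marked point can move along the line.
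\end{enumerate}
\end{parg}

\section{Preliminary results on covering families}\label{cov}
The proof of the first lemma combines the degree bound of \cite{KMM} with a birational boundedness argument in the style of \cite{HMX}. Notice that $V$ may have arbitrary singularities.
\begin{lemma}\label{picard}
There is a function $g(v,d)$, increasing in both variables, with the following property. Let $V$ be a projective variety of dimension at most $v$, and $H$ an ample Cartier divisor on $V$. If two general points of $V$ lie on an irreducible rational curve of $H$-degree at most $d$, then $\rho_V\leq g(v,d)$.
\end{lemma}
\begin{proof}
Here ``bounded'' means bounded in terms of $v$ and $d$. Set $e:=\dim V$ and let $\mu\colon\w V\to V$ be a resolution; we omit pull-backs from the notation. Two general points of $\w V$ are joined by a free curve $C$, of fixed class, with $H\cdot C\leq d$. Every nef divisor $P$ on $\w V$ satisfies $P^e\leq(P\cdot C)^e$ \cite[V.2.9]{Kol96}.

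Since $H$ is nef and big, $|K_{\w V}+mH|$ defines a birational map for some $m$ depending only on $e$ \cite[Th.~5.9]{Kol97}. We can assume that its movable part $L$ is free. As $K_{\w V}\cdot C<0$, we have $L\cdot C\leq md$. Hence the image of $\w V$ under $|L|$ has bounded degree, and belongs to a bounded family. By noetherian induction, this image has a resolution $V_1$ with $\rho_{V_1}$ bounded, carrying a very ample divisor $L_1$ such that $|aL-L_1|\neq\emptyset$ for a bounded $a$. We can assume that $\nu\colon\w V\to V_1$ is a morphism. Now $(L_1+H)\cdot C$ is bounded, hence so are $(L_1+H)^e$, $L_1\cdot H^{e-1}$, and $u:=H\cdot L_1^{e-1}$.

The big divisor $H_1:=\nu_*H$ has $L_1$-degree $u$. A prime divisor of degree $k$ in $V_1$ lies in a member of $|kL_1|$, so $uL_1-H_1$ is pseudoeffective. By the negativity lemma
$$\nu^*H_1=H+\sum_i m_iE_i,$$
where the $E_i$ are the $\nu$-exceptional prime divisors, and the $m_i$ are non-negative integers. Therefore
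$$\sum_im_iE_i\cdot H^{e-1}\leq u\,L_1\cdot H^{e-1}$$
is bounded. Suppose that $E_i$ is not $\mu$-exceptional. Then $E_i\cdot H^{e-1}\geq 1$. Moreover a $\nu$-contracted curve $\Gamma$ through a general point of $E_i$ has $H\cdot\Gamma>0$, so that $(\sum_jm_jE_j)\cdot\Gamma<0$ and $m_i\geq 1$. Thus the number $t$ of such $E_i$ is bounded. Finally, the $\mu$-exceptional divisors are linearly independent modulo $\mu^*\Nu(V)$, which gives $\rho_V\leq\rho_{V_1}+t$.
\end{proof}

\begin{proposition}\label{orbits}
There is a function $k(v,d)$ with the following property. Let $W\subseteq X$ be a subvariety, and let $\gamma_1,\dotsc,\gamma_k\in\N(X)$ be linearly independent, with $k=k(v,d)$ and $\deg\gamma_j\leq d+j$. Suppose that, for every $j$, a general point of $W$ lies on an irreducible rational curve of class $\gamma_j$ contained in $W$.

Then for some class $\gamma$ in the span of the $\gamma_j$, the irreducible rational curves of class $\gamma$ through a general point of $W$ cover a set of dimension greater than $v$.
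\end{proposition}
\begin{proof}
Set $d_1:=d+1$, $d_{t+1}:=2d_t+d+g(v,d_t)+1$, and $k:=g(v,d_v)+1$.

Let $\w W$ be a resolution of $W$. For every $j$ there is a component $\mathcal F_j$ of the space of free curves on $\w W$, whose class in $X$ is $\gamma_j$. For any component $\mathcal G$ of this space, let $e(\mathcal G)\geq 1$ be the dimension of the locus covered by the curves of $\mathcal G$ through a very general point $y$. Let $V$ be an irreducible component of the closure of this locus. It has dimension $e(\mathcal G)$, and a very general point of $V$ is very general in $\w W$.

Say that a component $\mathcal G'$ \emph{leaves} $V$ if a general point of $V$ lies on a curve of $\mathcal G'$ not contained in $V$. In this case we attach these curves to the curves of $\mathcal G$ through $y$. We get an irreducible family of unions of two free curves, covering a set of dimension greater than $\dim V$. They can be smoothed keeping $y$ fixed. This gives a component $\mathcal G''$, whose class is the sum of those of $\mathcal G$ and $\mathcal G'$, with $e(\mathcal G'')>e(\mathcal G)$.

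Suppose that $\mathcal G$ has degree at most $d_t$, and that $t\leq e(\mathcal G)\leq v$. We claim that $V$ is left by $\mathcal G$, or by some $\mathcal F_j$ with $j\leq g(v,d_t)+1$. Indeed, if $\mathcal G$ does not leave $V$, the curves of $\mathcal G$ through a general point of $V$ cover a dense subset of $V$. By Lemma \ref{picard}, the image of $V$ in $X$ has Picard number at most $g(v,d_t)$. So it cannot contain curves in $g(v,d_t)+1$ independent classes, and the claim follows.

We obtain $\mathcal G''$ of degree at most $d_{t+1}$, with $e(\mathcal G'')\geq t+1$. Starting from $\mathcal F_1$, we get the statement in at most $v$ steps.
\end{proof}

\section{Chains of curves with independent classes}\label{chains}
\begin{parg}[Set-up]\label{setup}
In this section and in the next one we fix a subspace $\K\subseteq\Nu(X)$, positive integers $c$ and $R$, and a subvariety $Z\subset X$ of dimension $n-c$, such that:
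\begin{equation}\label{max}
\rk Z=0,\quad\text{and}\quad\rk F>R\ \text{ for every subvariety $F$ with $\dim F>n-c$.}
\end{equation}
Classes of curves are called \emph{independent} if their images in $\K^*$ are linearly independent.

A \emph{string} is a curve starting on $Z$, with $d\leq R$ pieces, whose classes $\ell_1,\dotsc,\ell_d$ are independent and of degree one. The strings with given classes form a closed subset $\Sigma(\ell_1,\dotsc,\ell_d)\subseteq Q(\ell_1+\cdots+\ell_d)$.
\end{parg}
\begin{lemma}\label{strings}
Suppose that $\Sigma:=\Sigma(\ell_1,\dotsc,\ell_d)$ is not empty.
\begin{enumerate}[$(1)$]
\item The map $q$ is finite on $\Sigma$. The image in $\K^*$ of any curve in $q(\Sigma)$ is a linear combination of $\ell_1,\dotsc,\ell_d$.
\item $\Sigma$ has pure dimension $n-c$.
\item If $\K$ is $s$-thin, the fibers of $p\colon\Sigma\to Z$ have dimension at most $s(c+1)$.
\end{enumerate}
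\end{lemma}
\begin{proof}
Consider a family of strings over a curve $\Gamma$. Let $x_0=p,x_1,\dotsc,x_d=q$ be the evaluations at the ends of the pieces, and $t_i$ the degree of $\psi$ for the $i$-th piece. By \eqref{LP}:
\begin{equation}\label{ti}
(x_{i-1})_*[\Gamma]=(x_i)_*[\Gamma]+t_i\ell_i.
\end{equation}
If $x_{i-1}$ is constant and $t_i=0$, then $x_i$ is constant, and the $i$-th piece is constant in $Q(\ell_i)$. This is clear for a family of ghosts. Otherwise, the surface swept out by the piece has a contracted section with self-intersection zero, so its image in $X$ is a curve by the Hodge index theorem.

The image of $(x_0)_*[\Gamma]$ in $\K^*$ is zero, so \eqref{ti} gives the second part of (1). If $q$ is constant, independence gives $t_i=0$ for all $i$. Then every $x_i$ is constant, and $\Gamma$ is contracted in $\Sigma$. This proves (1).

By (1) and \eqref{max} we have $\dim\Sigma\leq n-c$. Every component has dimension at least $n-c$, by \ref{Q}$(b)$ and induction on $d$. This proves (2).

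For (3), let $T$ be a component of a fiber of $p$. By (1) and thinness, there is a subvariety $T'\subseteq T$ with $\dim T'\geq\dim T-s$ and $\rk q(T')\leq s$. Let $T_i'$ be its truncation after the $i$-th piece; $T_0'$ is a point.

We show that the fibers of $T_i'\to T_{i-1}'$ have dimension at most $c$. Such a fiber maps finitely to the union $P$ of the lines of class $\ell_i$ through a point $y$ of $Z_{i-1}:=q(\Sigma(\ell_1,\dotsc,\ell_{i-1}))$, where $Z_0:=Z$. Every component of $P$ contains $y$. By \eqref{ti} every curve in $P$ has class in $\Q\ell_i$, so $P\cap Z_{i-1}$ is finite by (1). Since $Z_{i-1}$ has pure codimension $c$, we get $\dim P\leq c$.

If $\dim T_i'>\dim T_{i-1}'$, take a curve $\Gamma$ in $T'$ which is contracted in $T_{i-1}'$ but not in $T_i'$. It has $t_1=\cdots=t_{i-1}=0$ and $t_i\neq 0$, and $q_*[\Gamma]=-\sum_jt_j\ell_j$. The classes so obtained for different $i$ are independent, hence there are at most $s$ such indices. Thus $\dim T'\leq sc$.
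\end{proof}

A subvariety $T\subseteq Q(\beta)$ is \emph{regular} if $p(T)\subseteq Z$ and $T$ contains a string.
\begin{lemma}\label{regular}
Let $T$ be regular of degree $d$, and suppose that its general member has $r$ pieces. Then $\dim T\leq n-c+d-r$. If equality holds, then:
\begin{enumerate}[$(1)$]
\item $T$ contains a subvariety of dimension $n-c$ consisting of strings;
\item the last piece of the general member is irreducible;
\item if $q$ is generically finite on $T$, each piece of the general member is irreducible or a ghost.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix a string in $T$, with classes $\ell_1,\dotsc,\ell_d$. By imposing its $d-r$ further joints we get a subvariety $T_0\subseteq T\cap\Sigma(\ell_1,\dotsc,\ell_d)$, of codimension at most $d-r$ in $T$. Lemma \ref{strings}(2) gives the inequality, and (1).

Assume that equality holds. If $d=1$ we conclude by \ref{Q}$(b)$, so let $d\geq 2$, and suppose that the general member has a branch. Lifting $T$ to a family and specializing to the string, we see that the branch is a line, with one of the classes $\ell_i$. We remove it and stabilize. This gives a subvariety $T^-\subseteq Q(\beta-\ell_i)$ with $q(T^-)=q(T)$. It is regular, because it contains our string with the $i$-th piece, a ghost, omitted. If the piece carrying the branch is not a ghost, the general member of $T^-$ still has $r$ pieces, and the inequality gives $\dim T^-<\dim T$. This proves (3).

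Suppose now that the branch is on the last piece. Either the spine of this piece is contracted, or $\dim T^-<\dim T$ and the branch moves along the spine. In both cases a line of class $\ell_i$ passes through the end point of the general member, and hence through every point of $q(T)$.

The $i$-th piece of every member of $T_0$ is a ghost. Omit it, and attach at the end a line of class $\ell_i$, with an arbitrary second marked point. Since $\dim q(T_0)=n-c$, we get a set of strings of dimension greater than $n-c$. This contradicts Lemma \ref{strings}(2), and proves (2).
\end{proof}

We say that a regular $T$ of degree $d$ is \emph{exact of length $k$} if its general member has $k$ pieces, their classes are independent, and
$$\dim q(T)=n-c+d-k.$$
Then $d\leq k+c$, the map $q$ is generically finite on $T$, and all of Lemma \ref{regular} applies. We regard $Z$ itself as exact of length and degree zero, with $p=q$.
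\begin{lemma}\label{exact}
Let $S$ be a family of degree $d\leq R$ with $p(S)\subseteq Z$. If $\dim q(S)\geq n-c+d-\rk S$, then the image of $S$ in $Q(\beta)$ is exact of length $\rk S$. In particular equality holds.
\end{lemma}
\begin{proof}
The inequality is preserved when we pass to a subfamily as in Lemma \ref{descent}. So it holds for some subfamily $S'$ with $\rk q(S')\leq\rk S'\leq d$. By \eqref{max} we have $\dim q(S')\leq n-c$, hence $\rk S'=d$, and the members of $S'$ are strings. Thus the image $T$ of $S$ is regular. If its general member has $r$ pieces, then $r\geq\rk S$, and
$$n-c+d-\rk S\leq\dim q(T)\leq\dim T\leq n-c+d-r.$$
All these are therefore equalities.
\end{proof}

\begin{lemma}\label{smoothing}
Let $T\subseteq Q(\beta)$ be exact of length $m$, with pieces of classes $\beta_1,\dotsc,\beta_m$. Let $1\leq i<m$, and suppose that the truncation of $T$ after the $i$-th piece is contained in an exact $T^*$. Then there are subvarieties
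$$T\subseteq\wi T_{m-1}\subseteq\wi T_{m-2}\subseteq\cdots\subseteq\wi T_i\subseteq Q(\beta)$$
such that $p(\wi T_i)\subseteq p(T^*)$, and the last piece of the general member of $\wi T_j$ is irreducible, of class $\beta_{j+1}+\cdots+\beta_m$.
\end{lemma}
\begin{proof}
Set $\alpha_j:=\beta_1+\cdots+\beta_j$ and $e_j:=n-c+\deg\alpha_j-j$.

We first construct regular subvarieties $T_j\subseteq Q(\alpha_j)$ of dimension $e_j$, for $j=i,\dotsc,m$, which contain the truncation of $T$ and have joints at $\alpha_1,\dotsc,\alpha_{j-1}$. By Lemma \ref{regular} it is enough to have $\dim T_j\geq e_j$. We get $T_i$ from $T^*$ by imposing joints. Given $T_{j-1}$, choose a component $Y_j$ of $T_{j-1}\times_XM(\beta_j)$ whose image $T_j$ contains the truncation of $T$, and on which the second curve is generically irreducible. This is possible by Lemma \ref{regular}(3) and \ref{Q}$(b)$, and $\dim Y_j=\dim T_j\geq e_j$. Notice that $T_m=T$.

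Because of ghosts, we smooth the joints one at a time, with the help of an auxiliary curve. Let $\gamma$ be the class of a very free curve through a general point of $q(T)$, and set $\gamma_j:=\beta-\alpha_j+\gamma$. We construct subvarieties $U_m\subseteq\cdots\subseteq U_i$ of $Q(\beta+\gamma)$ such that $q(U_j)=X$, and $U_j$ is the image of a component of $T_j\times_XM(\gamma_j)$ on which the second curve is generically irreducible. This curve is then free, so $U_j$ dominates $T_j$ and has dimension $e_j+\deg\gamma_j-1$.

The very free curve gives $U_m$. Given $U_j$ with $j>i$, write its general member as $\sigma\cup C\cup f$, with $(\sigma,C)$ general in $Y_j$, and consider $(\sigma,C\cup f)\in T_{j-1}\times_XM(\gamma_{j-1})$. Near this point, the locus where the node between $C$ and $f$ survives has dimension $e_j+\deg\gamma_j-1$. By \ref{Q}$(b)$, every component has dimension at least
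$$e_{j-1}+\deg\gamma_{j-1}-1=e_j+\deg\gamma_j.$$
So the node is smoothed in any component through our point, and this gives $U_{j-1}$.

Now impose on $U_i$ the joint at $\beta$, keeping $U_m$. The curve after this joint is generically irreducible and free, so it depends on $\deg\gamma-1$ parameters once its starting point is fixed. The truncation $\wi T_i$ at $\beta$ therefore has dimension at least $n-c+\deg\beta-(i+1)$. It contains $T$, and $p(\wi T_i)\subseteq p(T^*)$.

Finally impose the joints at $\alpha_{i+1},\dotsc,\alpha_{m-1}$ in this order, keeping $T$. We get regular subvarieties $\wi T_j$, with joints at $\alpha_1,\dotsc,\alpha_j$, of dimension at least $n-c+\deg\beta-(j+1)$. By Lemma \ref{regular}, the general member has no other joint, and its last piece is irreducible.
\end{proof}

\section{Constructing a long chain of trivial curves}\label{constr}
We keep the set-up \ref{setup}.
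\begin{parg}[Positivity]
Let $A\in H+\K$. We consider sets $\U$ of stable maps which meet each $M(\beta)$ in a constructible subset, and such that $A$ vanishes on all partial classes of their members. We say that $\U$ is \emph{$A$-positive} if the divisor $\Theta(A)$ is effective for every family over a curve whose general member is in $\U$.

Let $\U$ be a set of curves with $A$-trivial pieces, or a constructible subset of $X$, and let $x\in X$. We denote by $\U*x$ the set of curves obtained by attaching, at the end of a member of $\U$, an irreducible very free curve ending at $x$.
\end{parg}
\begin{remark}\label{closure}
Suppose that $\U$ is $A$-positive. Restricting to general curves, we see that $\Theta(A)$ is effective for every family whose general member is in $\U$. An effective divisor restricts to an effective divisor on any curve not contained in its support. Hence $\U$ stays $A$-positive if we add the curves in its closure whose partial classes are $A$-trivial.
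\end{remark}
The next lemma needs no assumption on the deformations of the curve that we attach.
\begin{lemma}\label{gluing}
Suppose that $\U*x$ is $A$-positive. Let $\U'$ be the set of curves obtained by attaching an irreducible $A$-trivial rational curve at the end of a member of $\U$. Then $\U'*x$ is $A$-positive.
\end{lemma}
\begin{proof}
Take a family over a curve, with general member $\sigma\cup g\cup f$ in $\U'*x$. Here $g,f\colon\pr^1\to X$ are marked at $0$ and $\infty$, $g(\infty)=f(0)$, and $f$ is very free.

After a base change, the curves $f_k(z):=f(z^k)$ form a family too. In its special members, a joint $uv=t^a$ with partial class $\alpha$ is replaced by a joint $uv=t^{a/k}$ with partial class $k\alpha$. Hence $\Theta(A)$ does not change when we replace $f$ by $f_k$. By Rem.~\ref{closure} it is enough to show that, for $k$ large, $g\cup f_k$ is a limit of irreducible very free curves with the same end points.

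Let $\Sigma\subset\pr^1_z\times\pr^1_w\times\operatorname{Spec}\mathbb C[[t]]$ be given by $z=tw$. Its central fiber is $F=C_0+C_1$, where $C_0=\{z=t=0\}$ and $C_1=\{w=\infty,\,t=0\}$. Let $\sigma_0=\{z=w=0\}$ and $\sigma_1=\{z=w=\infty\}$. The morphisms $g(w)$ and $f(z^k)$ agree on the scheme $kC_0\cap C_1$. Using the first on $kC_0+\sigma_0$, and the second on $C_1+\sigma_1$, we get a morphism
$$h\colon F+G\longrightarrow X,\qquad\text{where }G:=(k-1)C_0+\sigma_0+\sigma_1.$$
The bundle $E:=h^*T_X\otimes\mathcal O_F(-(k-1)C_0)$ restricts to $g^*T_X(k-1)$ on $C_0$, and to $f_k^*T_X(1-k)$ on $C_1$. Both are ample for $k$ large. Thus $H^1(F,E(-\sigma_0-\sigma_1))=0$.

The obstruction to extending a morphism from $jF+G$ to $(j+1)F+G$ lies in this group. So $h$ extends to the formal completion of $\Sigma$, and hence to $\Sigma$, and it is constant on $\sigma_0$ and on $\sigma_1$. Since $E$ is ample, the generic fiber is very free.
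\end{proof}

\begin{lemma}\label{foot}
Let $T$ be exact, with $A$-trivial pieces, and set $B:=p(T)$. Let $S$ be a family with image $T$, and $S^\circ$ the set of its members having the same dual graph as the general one. Then $S^\circ*x$ is $A$-positive if and only if $B*x$ is.
\end{lemma}
\begin{proof}
Omitting ghosts does not change $\Theta(A)$. By Lemma \ref{regular}(3), it turns $\sigma\in S^\circ$ into a chain $\sigma'$ of irreducible $A$-trivial curves. So if $B*x$ is $A$-positive, then $S^\circ*x$ is too, by Lemma \ref{gluing}.

Conversely, suppose that $S^\circ*x$ is $A$-positive, and take a family over a curve with general member $f\in p(S^\circ)*x$. After a base change we can form a family with general member $\sigma\cup\bar\sigma'\cup f$, where $\sigma\in S^\circ$ starts where $f$ does, and $\bar\sigma'$ is $\sigma'$ with the marked points exchanged. The contributions of $\sigma$ and $\bar\sigma'$ to $\Theta(A)$ cancel, by \ref{stable}. Hence $p(S^\circ)*x$ is $A$-positive, by Lemma \ref{gluing}. Since the starting point of a very free curve can be moved freely with the end point fixed, $B*x$ is in the closure of $p(S^\circ)*x$, and we conclude by Rem.~\ref{closure}.
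\end{proof}

\begin{lemma}\label{small}
Let $B\subseteq Z$ be a subvariety such that $B*x$ is $A$-positive for some $x$. For $z\in B$, let $\Omega_z$ be the set of points joined to $z$ by a chain of irreducible $A$-trivial rational curves. If $z$ is very general, then $\Omega_z$ is a countable union of constructible sets of dimension at most $n-\dim B$.
\end{lemma}
\begin{proof}
Consider a family over a curve, with $p$ in $B$ and $q$ constant, whose general member is such a chain. By attaching a fixed very free curve ending at $x$, we see that $\Theta(A)$ is effective. As $A-H$ is trivial on $Z$, \eqref{LP} gives $p^*H+\Theta(A)\equiv 0$. So $p$ is constant.

Therefore the constructible set of pairs $(z,y)\in B\times X$ joined by a chain of given degree has finite fibers over $X$. It has dimension at most $n$, and the statement follows.
\end{proof}

We call a pair $(A,T)$ \emph{admissible} if $A\in H+\K$, $T$ is exact with $A$-trivial pieces, and $p(T)*x$ is $A$-positive for very general $x$. The pair $(H,Z)$ is admissible, because $\Theta(H)$ has positive coefficients.
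\begin{proposition}\label{step}
Let $(A,T)$ be admissible, with $T\subseteq Q(\beta)$ of length $k\leq R-c-1$. Then there is an admissible pair $(A',T')$ such that $T'$ has length $k+1$, and either $T'\subset T$, or $T'$ has a joint at $\beta$ and its truncation is contained in $T$. (For $k=0$, the last condition means $p(T')\subseteq Z$.)
\end{proposition}
\begin{proof}
Set $d:=\deg\beta$, and let $S$ be a family mapping generically finitely onto $T$ (a resolution of $Z$ if $k=0$). For every class $\gamma$, consider the components of $S\times_XM(\gamma)$ on which the second curve is generically irreducible and very free. For each of them, choose a family $Y$ of glued curves, of class $\beta+\gamma$, generically finite over the component. We get countably many families $Y$. Each dominates $S$, and has
$$q(Y)=X,\qquad\dim Y=\dim T+\deg\gamma-1.$$
Let $Y_x$ be the fiber of $q$ over a very general $x$. We call a prime divisor $E\subset Y$ \emph{essential} if $q(E)=X$, and the map sending a general member of $E$ to its last piece, seen in the spaces $Q$ of \ref{Q}, is generically finite.

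\begin{parg}\label{neg}
Let $L\in\Q_{\geq 0}H+\K$ be trivial on the pieces of $T$, and suppose that $\ord_E\Theta(L)\geq 0$ for every essential $E\subset Y$. We show that $\Theta(L)$ is effective on $Y_x$, and that $L\cdot\gamma\geq 0$ if $\dim Y_x>0$.

We use the contraction to a space of polynomials introduced by Givental \cite{Giv}. Embed $X$ in $\pr^N$, with coordinates $X_0,\dotsc,X_N$ all equal to $1$ at $x$. For a point of $Y_x$, consider the curve of class $\gamma$. On the last component of its spine choose a coordinate $z$, equal to $\infty$ at the second marked point and to $0$ at the other end. Retract the curve onto this component. The zeros of $X_i$ become the roots of a monic polynomial $F_i(z)$; each part of the curve which is retracted to a point contributes a root with multiplicity its degree in $\pr^N$.

Since $z$ is defined up to a scalar, and the roots stay away from $\infty$, the lower coefficients of the $F_i$ are sections of positive powers of $\psi$ on $Y_x$. By stability they have no common zero. So they define a morphism $\chi$ from $Y_x$ to a weighted projective space, and $\psi$ is the pull-back of an ample class. The morphism $\chi$ is generically finite, because the $F_i$ determine an irreducible curve, and $q$ is generically finite on $S$. Moreover $\chi$ depends only on the last piece, seen in $Q$. Hence it contracts $E\cap Y_x$ for every non-essential component $E$ of $\Theta(L)$.

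By \eqref{LP}, on $Y_x$ we have
$$\Theta(L)\equiv(L\cdot\gamma)\psi-p^*L,$$
and $p^*L$ is nef because $\K$ is trivial on $Z$. So $-\Theta(L)$ is $\chi$-nef, and $\Theta(L)$ is effective by the negativity lemma. Since $\psi$ is big, we also get $L\cdot\gamma\geq 0$ if $\dim Y_x>0$.
\end{parg}

\begin{parg}\label{direction}
We have $\dim\K=\rk X>R>k$, so some non-zero $D\in\K$ is trivial on the pieces of $T$. Rational curves span $\N(X)$, and hence very free curves do too, by the smoothing in the proof of Lemma \ref{gluing}. Up to changing the sign of $D$, there is a very free class $\gamma$ with $D\cdot\gamma<0$. Taking a multiple, we can assume that $\deg\gamma>n+1$. By \ref{neg} with $L=D$, there is an essential divisor $E$ with $\ord_E\Theta(D)<0$, provided that a very free curve of class $\gamma$ meets $q(T)$. This last condition holds after adding to a large multiple of $\gamma$ the class of a fixed very free curve joining $q(T)$ to a general point, and smoothing.
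\end{parg}

\begin{parg}\label{count}
Let $E$ be an essential divisor, in any $Y$, with $\ord_E\Theta(D)\neq 0$. Deleting the last piece of its general member we get a family $S_E$, of some degree $d'\geq d$. We show that its image $T_E$ is exact of length $k+1$.

Suppose that the last piece has a spine of degree $a\geq 0$, and $a'$ branches. Then $a+a'\leq\deg\gamma+d-d'$. Since $q(E)=X$, this spine is free or constant. In $Q$, such pieces starting on $q(S_E)$ depend on at most $\dim q(S_E)+a+a'-1$ parameters. As $E$ is essential, we get
$$\dim T+\deg\gamma-2=\dim E\leq\dim q(S_E)+\deg\gamma+d-d'-1,$$
that is,
\begin{equation}\label{ineq}
\dim q(S_E)\geq n-c+d'-(k+1).
\end{equation}
In particular $d'\leq k+c+1\leq R$. The general member of $E$ has a partial class $\alpha_E$ with $D\cdot\alpha_E\neq 0$, so $\rk S_E\geq k+1$. By Lemma \ref{exact} and \eqref{ineq}, $T_E$ is exact of length $k+1$.

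Thus $\alpha_E$ is the only partial class of the general member of $E$ which is not one of the general member of $Y$. For $L$ trivial on the pieces of $T$, this gives
\begin{equation}\label{order}
\ord_E\Theta(L)=(L\cdot\alpha_E)\ord_E\Delta_{\alpha_E}.
\end{equation}
Since $\alpha_E$ is effective of degree at most $R$, only finitely many classes $\alpha_E$ occur.
\end{parg}

\begin{parg}
By Lemma \ref{foot} and Rem.~\ref{closure}, $\Theta(A)$ is effective on every $Y_x$. Hence $\ord_E\Theta(A)\geq 0$ for every essential $E$. Set
$$t:=\min\Bigl\{\frac{A\cdot\alpha_E}{-D\cdot\alpha_E}\ \Big|\ E\text{ essential, }\ord_E\Theta(D)<0\Bigr\}\geq 0,\qquad A':=A+tD.$$
The minimum exists by \ref{direction} and \ref{count}. Let $E$ attain it, and set $T':=T_E$. The pieces of $T'$ are $A'$-trivial, and $T'$ is related to $T$ as in the statement.

By \eqref{order}, $\Theta(A')$ has non-negative order along all essential divisors. By \ref{neg} it is effective on every $Y_x$. A family over a curve with general member in $S^\circ*x$ lifts to some $Y_x$ after a base change, so $S^\circ*x$ is $A'$-positive. By Lemma \ref{foot}, $p(T)*x$ is $A'$-positive, and so is its subset $p(T')*x$.\qedhere
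\end{parg}
\end{proof}

\section{The bound on thin subspaces}\label{proof}
\begin{proof}[Proof of Th.~\ref{thin}]
With the function $k(v,d)$ of Prop.~\ref{orbits}, define:
\begin{gather*}
v:=s(s+2),\qquad j_0:=0,\qquad j_{t+1}:=j_t+k(v,j_t+s),\qquad J:=j_{s+1},\\
N:=1+v(J+s),\qquad R:=N+s,\qquad b(s):=s(R+1).
\end{gather*}
Suppose that $\K$ is $s$-thin and that $\dim\K>b(s)$.

\begin{parg}\label{jump}
We reduce to the set-up \ref{setup}. Let $r_c$ be the least rank of a subvariety of codimension at most $c$. We have $r_0=\dim\K$ and $r_s\leq s$, so $r_{c-1}>r_c+R$ for some $c\in\{1,\dotsc,s\}$. Let $Z$ be a subvariety of codimension $c$ and rank $r_c$. Replace $\K$ by the subspace of classes trivial on $Z$. It is still $s$-thin, and ranks drop by at most $r_c$, so \eqref{max} holds.
\end{parg}

\begin{parg}
Starting from $(H,Z)$, Prop.~\ref{step} gives admissible pairs $(A_l,T_l)$ of length $l$, for $l=1,\dotsc,N$. The subvarieties $p(T_l)\subseteq Z$ form a decreasing sequence. By Lemmas \ref{regular}(1) and \ref{strings}(3), their codimension in $X$ is at most $c+s(c+1)\leq v$. So there is $l\geq 1$ such that, for $m:=l+J+s\leq N$,
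$$p(T_l)=p(T_m)=:B.$$

Set $A:=A_m$, and let $\beta_1,\dotsc,\beta_m$ be the classes of the pieces of $T_m$. The class of $T_l$ is $\beta_1+\cdots+\beta_i$ for some $i$. Since its degree is at most $l+c$, we have $m-i\geq J$. We apply Lemma \ref{smoothing} with $T=T_m$ and $T^*=T_l$. All the subvarieties $\wi T_j$ that we get have $p(\wi T_j)=B$.

By Lemma \ref{regular}(3), every irreducible component of a stable map over a general point of $T_m$ is $A$-trivial. This property is preserved by small deformations, so it holds for the general member of each $\wi T_j$.
\end{parg}

\begin{parg}
For $j=1,\dotsc,J$ set $\gamma_j:=\beta_{m-j+1}+\cdots+\beta_m$. These classes are linearly independent and $A$-trivial, and $\deg\gamma_j\leq j+c$. Let $W_j$ be the closure of the union of the last pieces of the general members of $\wi T_{m-j}$. It is irreducible, and it is covered by irreducible rational curves of class $\gamma_j$. Moreover
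$$q(T_m)\subseteq W_1\subseteq W_2\subseteq\cdots\subseteq W_J.$$
As $q(T_m)$ has codimension at most $c\leq s$, there is $t\in\{0,\dotsc,s\}$ such that $W_j$ is the same subvariety $W$ for all $j$ with $j_t<j\leq j_{t+1}$.

By Prop.~\ref{orbits}, the irreducible $A$-trivial rational curves through a very general $y\in W$ cover a set of dimension greater than $v$. On the other hand $y\in\Omega_z$ for a very general $z\in B$, so all these curves lie in $\Omega_z$. Since $n-\dim B\leq v$, this contradicts Lemma \ref{small}.\qedhere
\end{parg}
\end{proof}

\begin{proof}[Proof of Th.~\ref{main}]
$(i)$ Suppose that no $s+1$ of the $D_i$ meet. We show that their span $\K$ is $s$-thin. Given a subvariety $F$, choose a maximal set $I$ of indices such that $F\cap\bigcap_{i\in I}D_i\neq\emptyset$, and let $F'$ be a component of this intersection. We have $|I|\leq s$, so $\dim F'\geq\dim F-s$. The other $D_i$ are disjoint from $F'$, so $\rk F'\leq s$. Thus $r\leq b(s)$ by Th.~\ref{thin}.

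$(ii)$ We show that $\K:=\N(Z,X)^\perp$ is $s$-thin. Let $F$ be a subvariety; we can assume that $F\not\subseteq Z$. By properness, every point of $X\smallsetminus Z$ is the end point of a stable map of degree at most $s$ starting on $Z$. So there is a family $S$ of degree at most $s$ with $p(S)\subseteq Z$ and $q(S)=F$. Applying Lemma \ref{descent} at most $s$ times, we get a subfamily $S'$ with $\dim q(S')\geq\dim F-s$ and $\rk q(S')\leq\rk S'\leq s$. Thus $c(Z)=\dim\K\leq b(s)$.
\end{proof}

\section{Related results and examples}\label{last}
For a subvariety on which we assume only a bound on the codimension, the same proof gives the following.
\begin{proposition}\label{anyZ}
Let $X$ be a Fano manifold, and $Z\subset X$ a subvariety of codimension at most $s$. Then either $c(Z)\leq b(s)$, or there is a subvariety $F\subset X$ with $\dim F>s(c+1)$ for some $c\in\{1,\dotsc,s\}$, and $\N(F,X)\cap\N(Z,X)=\{0\}$. Such an $F$ is disjoint from $Z$.
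\end{proposition}
\begin{proof}
Set $\K:=\N(Z,X)^\perp$. In the proof of Th.~\ref{thin}, thinness is used twice. The first use is the inequality $r_s\leq s$ in \ref{jump}, and here $r_s=0$. The second is Lemma \ref{strings}(3). So if $c(Z)>b(s)$, a component of a fiber of $p$ on some $\Sigma(\ell_1,\dotsc,\ell_d)$ has dimension greater than $s(c+1)$. Let $F$ be its image under the finite map $q$. By \eqref{ti}, $\N(F,X)$ is contained in the span of the $\ell_i$, which meets $\N(Z,X)$ trivially. Hence $F\cap Z$ contains no curve, and since $\dim F>\codim Z$, it is empty.
\end{proof}

\begin{parg}[The size of $b(s)$]
A del Pezzo surface of degree one contains nine disjoint curves with independent classes: the eight exceptional curves of a morphism to $\pr^2$, and the transform of a general line. A product of $s$ such surfaces has $9s$ independent divisors, no $s+1$ of which meet. So the best constant in Th.~\ref{main}$(i)$ is at least $9s$, with equality for $s=1$ by Th.~\ref{cas}. A linear upper bound for this constant would give a linear bound for $\rho_X$ in terms of $\dim X$.
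\end{parg}

\begin{parg}[Varieties of Fano type]
The blow-up of $\pr^2$ at $r$ collinear points is a smooth surface of Fano type for every $r$, and it has $r$ disjoint curves with independent classes. So Th.~\ref{main} fails for varieties of Fano type, even with $s=1$ and in fixed dimension. The Fano condition enters our proof through the fact that every rational curve has anticanonical degree at least one, which bounds the number of pieces and branches of a curve in terms of its expected deformations.
\end{parg}

\end{document}
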